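# Bi-commutators: a new off-diagonal characterization and the failure of the product BMO lower bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Airta, Hytönen, Li, Martikainen and Oikari characterized the boundedness of $[T_1,[b,T_2]]:L^{p_1}L^{p_2}\to L^{q_1}L^{q_2}$ for non-degenerate Calderón–Zygmund operators in four of the nine regimes of exponents. We characterize a fifth regime. In the other four we prove that no characterization independent of the operators exists, and that the known upper bounds cannot be reversed even for Hilbert and Riesz transforms. In particular, the Ferguson–Lacey lower bound is false, and Nehari's theorem and weak factorization of $H^1$ fail on the bidisc.

## 1. Known and new results

Let $T=(T_1,T_2)$ be a pair of Calderón–Zygmund operators (CZOs) with standard kernels, acting in $x\in\mathbb R^{d_1}$ and $y\in\mathbb R^{d_2}$ respectively. For $b\in L^2_{\rm loc}$ define, as a form on $L^\infty_c$,
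$$C_T(b)=[T_1,[b,T_2]]=T_1bT_2+T_2bT_1-bT_1T_2-T_1T_2b. \tag{1}$$
Write $\|\cdot\|_{\vec p\to\vec q}$ for the operator norm from $L^{p_1}_xL^{p_2}_y$ to $L^{q_1}_xL^{q_2}_y$, where $1<p_i,q_i<\infty$.

A CZO with kernel $\mathcal K$ on $\mathbb R^d$ is *symmetrically non-degenerate* if for every $z$ and $t>0$ there is $z'\notin B(z,t)$ with $|\mathcal K(z,z')|,|\mathcal K(z',z)|\gtrsim t^{-d}$. We call an operator *classical* if it is a Fourier multiplier whose symbol is smooth off the origin and positively homogeneous of degree zero. The Hilbert, Riesz and Beurling transforms have both properties.

### Previous work

Put $\beta_i=d_i(1/p_i-1/q_i)$ if $p_i<q_i$, and $1/r_i=1/q_i-1/p_i$ if $p_i>q_i$. For symmetrically non-degenerate pairs, the main theorem of [1] compares $\|C_T(b)\|_{\vec p\to\vec q}$ with the following norms of $b$.

| | $p_1<q_1$ | $p_1=q_1$ | $p_1>q_1$ |
|---|---|---|---|
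| $p_2<q_2$ | $\sim\dot C^{0,\beta_1}_x(\dot C^{0,\beta_2}_y)$ | $\sim\dot C^{0,\beta_2}_y(\mathrm{BMO}_x)$ | $\lesssim\dot L^{r_1}_x(\dot C^{0,\beta_2}_y)$, $\gtrsim\dot C^{0,\beta_2}_y(\dot L^{r_1}_x)$ |
| $p_2=q_2$ | $\sim\dot C^{0,\beta_1}_x(\mathrm{BMO}_y)$ | $\lesssim\mathrm{BMO}_{\rm prod}$, $\gtrsim\mathrm{BMO}_{\rm rect}$ | $\lesssim\dot L^{r_1}_x(\mathrm{BMO}_y)$ |
| $p_2>q_2$ | $\sim\dot C^{0,\beta_1}_x(\dot L^{r_2}_y)$ | $\lesssim\mathrm{BMO}_x(\dot L^{r_2}_y)$ | $\lesssim\dot L^{r_1}_x(\dot L^{r_2}_y)$ |

The upper bounds hold for all CZOs. To my knowledge, none of the five incomplete entries has since been resolved.

The product BMO upper bound goes back to Ferguson–Sadosky [9] and Dalenc–Ou [7]. A matching lower bound was stated by Ferguson–Lacey [8] for Hilbert transforms, and in [12] for Riesz transforms. Holmes, Treil and Volberg [10] exhibited a gap in the proof of [8], which left the statement open. The equivalent Nehari problem on the bidisc is listed as open in 2026 by Bampouras–Perfekt [2] and Li–Wang [14], who solve it positively for Hankel operators in the Schatten classes $S^p$, $p<\infty$. A new proof of the rectangular BMO lower bound is in [15].

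### New results

For cubes $I\subset\mathbb R^{d_1}$ and $J\subset\mathbb R^{d_2}$, with $\langle\cdot\rangle$ denoting averages, let
$$\operatorname{osc}(b;I,J)=\frac1{|I||J|}\iint_{I\times J}\big|b(x,y)-\langle b(\cdot,y)\rangle_I-\langle b(x,\cdot)\rangle_J+\langle b\rangle_{I\times J}\big|\,dx\,dy,$$
$$\mathcal M_\beta b(x)=\sup_{I\ni x}\ \sup_J\ |J|^{-\beta/d_2}\operatorname{osc}(b;I,J).$$

**Theorem 1.** Let $p_1>q_1$ and $p_2<q_2$, and let $T_1,T_2$ be symmetrically non-degenerate CZOs. Then for all $b\in L^2_{\rm loc}$,
$$\|C_T(b)\|_{\vec p\to\vec q}\sim\|\mathcal M_{\beta_2}b\|_{L^{r_1}(\mathbb R^{d_1})}.$$
In the non-trivial range $\beta_2\le1$, this norm is equivalent to neither of the two norms in the table, so both bounds of [1] are strictly improved.

**Theorem 2.** For all $d_1,d_2\ge1$ there are Schwartz functions $b_N$, $N\ge1$, and a pair $U$ of convolution CZOs with the following properties. Let $1<q_i\le p_i<\infty$ for $i=1,2$, and put $\kappa=\frac12+\frac1{p_2}-\frac1{q_2}$.

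(a) $\|C_U(b_N)\|_{\vec p\to\vec q}\sim N^\kappa$. Hence $\|b_N\|_X\gtrsim N^\kappa$, where $X$ is the space giving the upper bound in the table.

(b) For every pair $T$ of classical operators, $\|C_T(b_N)\|_{L^2\to L^2}\lesssim1$, and
$$\|C_T(b_N)\|_{\vec p\to\vec q}\lesssim N^{\kappa-\delta}\qquad\text{whenever }0<\delta<\min\{1/p_1,1/p_2,1/q_1',1/q_2'\}.$$

The constants do not depend on $N$.

**Corollary 3.** Fix the exponents. There is a functional $\mathcal N$ such that $\|C_T(b)\|_{\vec p\to\vec q}\sim_T\mathcal N(b)$ for all $b$ and all symmetrically non-degenerate pairs $T$ if and only if $p_1<q_1$ or $p_2<q_2$.

**Corollary 4.**

(i) There is $b\in L^2\setminus\mathrm{BMO}_{\rm prod}$ such that $C_T(b)$ is bounded on every $L^p$, $1<p<\infty$, for every classical pair $T$.

(ii) There is a compact Hankel form on $H^2(\mathbb D^2)$ with no bounded symbol. Also, $H^1(\mathbb D^2)$ is strictly larger than the weak product $H^2(\mathbb D^2)\odot H^2(\mathbb D^2)$.

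(iii) For the pair $H$ of Hilbert transforms, the norms $b\mapsto\|C_H(b)\|_{L^p\to L^p}$, $2\le p<\infty$, are pairwise inequivalent.

Thus every entry of the table that admits an equivalence now has one. In the other four regimes the answer depends on the operators, and we do not describe it for an individual pair.

## 2. Proof of Theorem 1

Write $r=r_1$, $\beta=\beta_2$ and $W=\mathcal M_\beta b$. Cubes are open and axis-parallel. Let $M$ and $M^\#$ be the maximal and sharp maximal operators in $x$. We use the standard fact that $M$ and $T_1$ are bounded on $L^s_xL^t_y$ for $1<s,t<\infty$.

A family of cubes is *sparse* if its members $Q$ contain pairwise disjoint sets of measure $\gtrsim|Q|$. We need three known results.

**(A)** [1, Lemma 4.9 and Remark 4.8, arXiv numbering]. There is $A=A(T)$ such that for all $I,J$ there are $f_{I,J},g_{I,J}$, bounded in modulus by $1_{AI\times AJ}$, with
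$$|I||J|\operatorname{osc}(b;I,J)\lesssim|\langle C_T(b)f_{I,J},g_{I,J}\rangle|.$$
Multiplying $f_{I,J}$ by a unimodular constant, we may take the pairing to be non-negative.

**(B)** Lerner's oscillation formula, in the form given in [11]. For $u\in L^1(Q)$ there is a sparse family of cubes $P\subset Q$ with $1_Q|u-\langle u\rangle_Q|\lesssim\sum_P\langle|u-\langle u\rangle_P|\rangle_P1_P$.

**(C)** [13, Theorem 1.1]. For $u\in L^2_{\rm loc}$ and $f,g\in L^\infty_c(\mathbb R^{d_1})$ there is a union $\mathcal S$ of $3^{d_1}$ sparse families with
$$|\langle[u,T_1]f,g\rangle|\lesssim\sum_{Q\in\mathcal S}|Q|\Big(\big\langle|u-\langle u\rangle_Q||f|\big\rangle_Q\langle|g|\rangle_Q+\langle|f|\rangle_Q\big\langle|u-\langle u\rangle_Q||g|\big\rangle_Q\Big).$$

### Upper bound

By (B) and sparseness, $\int_Q|u-\langle u\rangle_Q||f|\lesssim\int_QM^\#u\,Mf$. Inserting this in (C) and using sparseness again gives
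$$|\langle[u,T_1]f,g\rangle|\lesssim\int M(M^\#u\,Mf)\,Mg+\int Mf\,M(M^\#u\,Mg). \tag{2}$$

Write $b_y=b(\cdot,y)$. Almost every $y$ is a Lebesgue point of $y\mapsto b_y\in L^1(B(0,n))$ for all $n$. Let $y\ne y'$ be two such points. For a cube $I$, regard $\Psi(z)=b_z-\langle b_z\rangle_I$ as a function with values in $L^1(I,dx/|I|)$. Its mean oscillation on $J$ is
$$\operatorname{osc}(b;I,J)\le|J|^{\beta/d_2}\inf_IW.$$
Telescope its averages over the cubes of side $2^{-k}|y-y'|$, $k\ge0$, centred at $y$ and at $y'$. Then compare the two largest cubes with a cube of side $3|y-y'|$ containing both. This gives $\|\Psi(y)-\Psi(y')\|\lesssim|y-y'|^\beta\inf_IW$. Since $I$ is arbitrary,
$$M^\#(b_y-b_{y'})\lesssim|y-y'|^\beta W. \tag{3}$$

Let $f,g\in L^\infty_c$. The pairing $\langle C_T(b)f,g\rangle$ involves $b$ only on a bounded rectangle containing both supports. Up to a multiplication operator, which contributes nothing to (1), $T_2$ is the weak limit on every $L^t$, $1<t<\infty$, of a sequence of its uniformly bounded truncations (see [1, Section 6]). So it suffices to estimate the truncations uniformly. For the truncation at $\varepsilon$, Fubini's theorem writes the pairing as
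$$\iint_{|y-y'|>\varepsilon}\mathcal K_2(y,y')\big\langle[T_1,b_y-b_{y'}]f_{y'},g_y\big\rangle\,dy\,dy'.$$
Apply (2) and (3). For each fixed $x$, apply the Hardy–Littlewood–Sobolev inequality to the resulting kernel $|y-y'|^{\beta-d_2}$. Hölder's inequality in $x$ then gives the bound
$$\|M(W\,Mf)\|_{L^{q_1}L^{p_2}}\|Mg\|_{L^{q_1'}L^{q_2'}}+\|Mf\|_{L^{p_1}L^{p_2}}\|M(W\,Mg)\|_{L^{p_1'}L^{q_2'}}.$$
Since $1/q_1=1/r+1/p_1$ and $1/p_1'=1/r+1/q_1'$, this is $\lesssim\|W\|_r\|f\|_{L^{p_1}L^{p_2}}\|g\|_{L^{q_1'}L^{q_2'}}$.

### Lower bound

Put $t_{I,J}=|J|^{-\beta/d_2}\operatorname{osc}(b;I,J)$. The function $W$ is the supremum of countably many of the functions $t_{I,J}1_I$. It therefore suffices to bound their maximum $W_0$ over a finite family of pairs.

For each $k\in\mathbb Z$, apply Vitali's lemma to the pairs with $2^k<t_{I,J}\le2^{k+1}$. This selects a subfamily $\mathcal F_k$ whose cubes $I$ are disjoint and whose triples cover the other cubes $I$ of that level. Then
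$$\|W_0\|_r^r\lesssim\sigma:=\sum_k\sum_{\mathcal F_k}2^{kr}|I|.$$
For $1<s<\infty$ we have
$$\Big\|\sum_k\sum_{\mathcal F_k}2^{kr/s}1_{AI}\Big\|_s\lesssim\Big\|\sum_k\sum_{\mathcal F_k}2^{kr/s}1_I\Big\|_s\lesssim\sigma^{1/s}. \tag{4}$$
The first inequality follows from duality and the maximal theorem. The second holds because at each point the sum is comparable to its largest term.

As in [11], take independent random signs $\epsilon_{I,J}$, and set
$$f=\sum_k\sum_{\mathcal F_k}\epsilon_{I,J}\frac{2^{kr/p_1}}{|J|^{1/p_2}}f_{I,J},\qquad g=\sum_k\sum_{\mathcal F_k}\epsilon_{I,J}\frac{2^{kr/q_1'}}{|J|^{1/q_2'}}g_{I,J}.$$
The triangle inequality in $y$ and (4) give $\|f\|_{L^{p_1}L^{p_2}}\|g\|_{L^{q_1'}L^{q_2'}}\lesssim\sigma^{1-1/r}$. By (A),
$$\mathbb E\langle C_T(b)f,g\rangle\gtrsim\sum_k\sum_{\mathcal F_k}2^{k(r-1)}t_{I,J}|I|\ge\sigma.$$
Hence $\|W_0\|_r\lesssim\sigma^{1/r}\lesssim\|C_T(b)\|_{\vec p\to\vec q}$.

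### Strictness

From now on, $\mathbf e$ is the first unit vector of the relevant Euclidean space. Let $\beta\le1$ and
$$b(x,y)=\sum_{k=1}^nu_k(x)\,(1-|y-10k\mathbf e|)_+.$$
Then $b_y-b_{y'}=\sum c_ku_k$ with $\sum|c_k|\le2|y-y'|^\beta$. This gives $W\lesssim\max_kM^\#u_k$. Taking $J$ around a single bump gives the reverse inequality.

If the $u_k$ are indicators of disjoint unit cubes, then $\|b\|_{\dot C^{0,\beta}_y(\dot L^r_x)}\lesssim1$, whereas $\|W\|_r\gtrsim n^{1/r}$.

Next let $u_k=\log^+(1/|x-x_k|)$, where $(x_k)$ is an $\varepsilon$-net in the unit ball. Then $W\lesssim(1+|x|)^{-d_1}$, so $\|W\|_r\lesssim1$. Since $b$ has compact support in $x$, subtracting a function of $y$ cannot decrease its $L^r_x(\dot C_y^{0,\beta})$ norm. Thus
$$\|b\|_{\dot L^r_x(\dot C^{0,\beta}_y)}\ge\|\max_ku_k\|_r\gtrsim\log(1/\varepsilon).\qquad\square$$

## 3. Construction of the symbols

We attach frequencies to the vertices of a binary tree, ordering sibling subtrees oppositely in the two variables. This arrangement and its critical branching come from Carleson's counterexample [5], as presented by Tao [16]. Simulating independent variables by widely separated frequencies is a classical device, used for example in [4].

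The additional idea is to let each branching decision depend only on a *difference* of an $x$-phase and a $y$-phase. The frequencies so created lie in two mixed cones, which the bi-commutator removes from its input.

### A branching process

Fix $N\ge1$. Let $V$ be the set of binary words of length at most $N$. The words of length $N$ are *leaves*, always denoted by $\ell$, and the other words are *internal*. Write $u\prec v$ if $u$ is a proper prefix of $v$.

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. Given $a:\mathbb T\to[0,1]$, define functions of $\theta\in\mathbb T^V$ by
$$w_v=\prod_{u\prec v}a(\theta_u),\qquad Z=\sum_\ell w_\ell,\qquad B=\sum_\ell w_\ell e^{\mathrm i\theta_\ell}.$$
Let $\mathbb E$ denote the mean over $\mathbb T^V$.

**Lemma 5.** There is a trigonometric polynomial $a$, depending on $N$, with $0\le a\le1$ and mean $1/2$, such that
$$\mathbb E\,Z|B|^2\ge N,\qquad\mathbb EZ^k\lesssim_kN^{k-1},\qquad\mathbb E|B|^k\lesssim_kN^{k/2-1}\qquad(k=1,\dots,N).$$

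*Proof.* First take $a=1_{[0,\pi)}$, and write $Z_n$ for $Z$ at depth $n$. Then $Z_0=1$. The variable $Z_{n+1}$ is the sum of two independent copies of $Z_n$, multiplied by an independent fair $\{0,1\}$-valued variable. So $\mu_k(n)=\mathbb EZ_n^k$ and $\pi_n=\mathbb P(Z_n>0)$ satisfy
$$\mu_k(n+1)=\mu_k(n)+\frac12\sum_{0<j<k}\binom kj\mu_j(n)\mu_{k-j}(n),\qquad\pi_{n+1}=\pi_n-\frac{\pi_n^2}2.$$
Hence $\mu_1=1$, $\mu_2(n)=n+1$, and $\mu_k(n)\lesssim_k(n+1)^{k-1}$ by induction on $k$. Also $1/\pi_{n+1}\ge1/\pi_n+1/2$, so $\pi_N\le2/N$.

Cauchy–Schwarz now gives $\mathbb EZ^{k/2}\lesssim_kN^{k/2-1}$ for every integer $k\ge1$. For $k=1$ this uses $\mathbb EZ^{1/2}\le\pi_N^{1/2}$.

The $w_\ell$ do not depend on the leaf variables, and $\sum w_\ell^2=Z$. Integrating in the leaf variables first gives $\mathbb EZ|B|^2=N+1$. By Khintchine's inequality it also gives $\mathbb E|B|^k\lesssim_k\mathbb EZ^{k/2}$.

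Finally, replace $a$ by a Fejér mean of sufficiently high order. The finitely many required inequalities persist by dominated convergence. $\square$

### Two orders of frequencies

Fix this $a$, of degree at most $D$, where $D\ge1$. Define two enumerations $j_1,j_2:V\to\{1,\dots,|V|\}$ recursively.

- Order 1 lists $v$, then the subtree rooted at $v0$, then the subtree rooted at $v1$.
- Order 2 lists $v$, then the subtree rooted at $v1$, then the subtree rooted at $v0$.

For a large number $K\ge100D$ put
$$\lambda_v^i=K^{2j_i(v)},\qquad\rho_v^i=\lambda_v^i/K,\qquad S_v^i=\{\xi_i\in\mathbb R^{d_i}:\rho_v^i\le|\xi_i|<K^2\rho_v^i\}.$$
For each $i$, the shells $S_v^i$ are disjoint and consecutive in order $i$.

From now on we regard $w_v,Z,B$ as functions of $(x,y)$, by substituting
$$\theta_v=\lambda_v^1\,\mathbf e\cdot x-\lambda_v^2\,\mathbf e\cdot y\quad(v\text{ internal}),\qquad\theta_\ell=\lambda_\ell^1\,\mathbf e\cdot x+\lambda_\ell^2\,\mathbf e\cdot y\quad(\ell\text{ a leaf}).$$

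Our Fourier convention is $f(z)=\int\hat f(\xi)e^{\mathrm i\xi\cdot z}d\xi$, and the *spectrum* of $f$ is the support of $\hat f$. Fix, independently of $N$, non-zero Schwartz functions $0\le\chi_i\le1$ on $\mathbb R^{d_i}$ with spectrum in the unit ball. Put $\chi=\chi_1\otimes\chi_2$ and
$$b_N=\chi B,\qquad f_N=\chi Z.$$

We record a consequence of the separation of frequencies.

**(F)** Let $G$ be a trigonometric polynomial of degree at most $2D$ in each $\theta_u$, involving only vertices $u$ with $j_i(u)<j_i(v)$. Then $G$, $\chi G$ and $\chi^2G$ have spectrum in $\{|\xi_i|\le\rho_v^i/10\}$.

Indeed, $2D\sum_{j<j_i(v)}K^{2j}+2\le4D\rho_v^i/K+2\le\rho_v^i/10$. In particular, (F) applies to $G=w_v$ for both $i$.

Now take a non-constant monomial of degree at most $2D$ in each variable, and let $\theta_v$ be its last variable in order $i$. By (F), its $i$-th frequency has modulus at least $\lambda_v^i/2$. Its products with $\chi$ and $\chi^2$ have spectrum in $\{\xi_i\in S_v^i\}$.

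**Lemma 6.** If $K$ is large enough, depending on $N$, then for all $x$ and all $1\le s<\infty$,
$$\int\chi_2Z^s\,dy\lesssim_sN^{s-1},\qquad\int\chi_2|B|^s\,dy\lesssim_sN^{s/2-1}, \tag{5}$$
$$\iint\chi^3Z|B|^2\gtrsim N, \tag{6}$$
$$\|\chi_2B(x,\cdot)\|_{\mathrm{BMO}(\mathbb R^{d_2})}\lesssim N^{1/2}. \tag{7}$$

*Proof.* For $G\in C(\mathbb T^V)$ and $\varphi\in L^1(\mathbb R^{d_2})$,
$$\int\varphi(y)G(\theta(x,y))\,dy\longrightarrow\mathbb EG\int\varphi\qquad(K\to\infty),$$
uniformly in $x$. For characters this is the Riemann–Lebesgue lemma, and the general case follows by uniform approximation.

Thus Lemma 5 gives (6), and gives (5) for $s=1,\dots,N$. Hölder's inequality extends (5) to $1\le s\le N$. For $s>N$ use $Z,|B|\le2^N\le2^s$.

For (7), fix $x$ and a cube $J$ of side $h$. Below, $o(1)$ refers to $K\to\infty$ and is uniform in $x$ and $J$. Call $v$ *fast* if $\lambda_v^2h\ge K$ and *slow* if $\lambda_v^2h<1/K$. At most one vertex is neither. Let $B'$ be the part of the sum $B$ over fast leaves.

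Expand $|B'|^2$ into monomials. Each monomial involving a fast variable has average $O(1/K)$ over $J$. The other monomials sum to the mean of $|B'|^2$ in the fast variables. Since $w_\ell^2\le w_\ell$, and $a\le1$ has mean $1/2$, we obtain
$$\langle|B'|^2\rangle_J\le\sum_{\ell\text{ fast}}2^{-\#\{u\prec\ell:\ u\text{ fast}\}}+o(1).$$
The fast vertices form a final segment of order 2. By induction on the depth, such a segment is a disjoint union of at most $N+1$ full subtrees. Each subtree contributes at most $1$ to the sum. So $\langle|\chi_2B'|^2\rangle_J\le N+2$ for large $K$.

If $h\ge1/K$, all vertices are fast and we are done. If $h<1/K$, then $\chi_2w_\ell e^{\mathrm i\theta_\ell}$ has oscillation $o(1)$ on $J$ for every slow leaf, because its ancestors are slow too. There is at most one remaining leaf, and its term is bounded by $1$. $\square$

Put $\phi_\ell=\chi w_\ell e^{\mathrm i\theta_\ell}$, so that $b_N=\sum_\ell\phi_\ell$. The norms $\|\hat\phi_\ell\|_1$ are bounded independently of $K$. Choose $K=K_N$ so large that Lemma 6 holds and
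$$\sum_\ell\varepsilon_\ell\le1,\qquad\text{where }\varepsilon_\ell=K^{-1}\|\hat\phi_\ell\|_1. \tag{8}$$
We also let $K_N$ grow so quickly that shells belonging to different $N$ are disjoint.

## 4. An embedding inequality

Let $E_v^i$ and $\Delta_v^i$ be the Fourier projections onto $\{|\xi_i|<\rho_v^i\}$ and $\{\xi_i\in S_v^i\}$. Define the cones
$$\Gamma_i=\bigcup_{t>0}\{\xi_i\in\mathbb R^{d_i}:|\xi_i-t\mathbf e|\le2t/K\}.$$

**Lemma 7.** Suppose that $F\in L^2$ and that $\hat F$ vanishes on $\Gamma_1\times(-\Gamma_2)$ and on $(-\Gamma_1)\times\Gamma_2$. Then
$$\sum_\ell\iint w_\ell\,|E_\ell^1E_\ell^2F|^2\le48\|F\|_2^2.$$

*Proof.* **Step 1: spectral gaps.** Call the numbers $\rho=K^{2j-1}$, $j\ge1$, *cuts*. Split $\hat F$ into four pieces according to whether each of $|\xi_1|,|\xi_2|$ lies in $\bigcup_\rho[\rho,2\rho)$. The pieces are orthogonal and satisfy the hypothesis. It suffices to prove the inequality with constant $12$ for one piece, which we again call $F$.

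Now any two frequencies of $F$ whose $i$-th components lie on opposite sides of a cut $\rho$ differ by at least $\rho/2$ in that component. This has the following consequence.

**(O)** Fourier restrictions of $F$ to opposite sides of $\{|\xi_i|=\rho\}$ are orthogonal in $L^2(w)$, provided that the weight $w$ is a trigonometric polynomial with spectrum in $\{|\xi_i|\le\rho/10\}$.

**Step 2: a monotone quantity.** Let $\Sigma_v^i=\sum_{u\succeq v}\Delta_u^i$, and define
$$\Phi(v)=\iint w_v\Big(|E_v^1E_v^2F|^2+3|\Sigma_v^1E_v^2F|^2+3|E_v^1\Sigma_v^2F|^2+12|\Sigma_v^1\Sigma_v^2F|^2\Big).$$
At the root, $w_\varnothing=1$ and $\Phi(\varnothing)\le12\|F\|_2^2$. So it suffices to prove, for internal $v$, that
$$\Phi(v0)+\Phi(v1)\le\Phi(v). \tag{9}$$

Fix $v$, and put $w=w_v$ and $w'=w\,a(\theta_v)=w_{v0}=w_{v1}$. Define
$$P_E^i=E_v^i,\qquad P_\Delta^i=\Delta_v^i,\qquad P_0^i=P_E^i+P_\Delta^i,$$
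$$P_1^1=\Sigma_{v0}^1,\qquad P_2^1=\Sigma_{v1}^1,\qquad P_1^2=\Sigma_{v1}^2,\qquad P_2^2=\Sigma_{v0}^2.$$
For each $i$, the frequency regions of $P_E^i,P_\Delta^i,P_1^i,P_2^i$ are consecutive. The definition of the two orders gives
$$E_{v0}^1=P_0^1,\qquad E_{v0}^2=P_0^2+P_1^2,\qquad E_{v1}^1=P_0^1+P_1^1,\qquad E_{v1}^2=P_0^2.$$
Write
$$F_{jk}=P_j^1P_k^2F,\qquad\nu_{jk}=\iint w|F_{jk}|^2,\qquad n_{jk}=\iint w'|F_{jk}|^2.$$
Since $a\le1$, we have $n_{jk}\le\nu_{jk}$.

By (F) and (O), the $F_{jk}$ with $j,k\in\{E,\Delta,1,2\}$ are orthogonal in $L^2(w)$. Therefore
$$\Phi(v)=\nu_{EE}+3\sum_{j\in\{\Delta,1,2\}}(\nu_{jE}+\nu_{Ej})+12\sum_{j,k\in\{\Delta,1,2\}}\nu_{jk}. \tag{10}$$
Apply (F) to the first child of $v$ in each order. By (O), the $F_{jk}$ with $j,k\in\{0,1,2\}$ are orthogonal in $L^2(w')$. Therefore
$$\Phi(v0)=(n_{00}+n_{01})+3(n_{10}+n_{11})+3n_{02}+12n_{12},$$
$$\Phi(v1)=(n_{00}+n_{10})+3n_{20}+3(n_{01}+n_{11})+12n_{21},$$
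and so
$$\Phi(v0)+\Phi(v1)\le2n_{00}+4\sum_{j=1}^2(n_{j0}+n_{0j})+12\sum_{j,k=1}^2\nu_{jk}. \tag{11}$$

**Step 3: the middle terms of (11).** If $j=E$ or $k=E$, the integrable function $w|F_{jk}|^2$ has spectrum in $\{|\xi_i|\le3\rho_v^i\}$ for at least one $i$. Since $3\rho_v^i<\lambda_v^i$, its integral against $e^{\mathrm im\theta_v}$ vanishes for all integers $m\ne0$. As $a$ has mean $1/2$,
$$n_{jk}=\tfrac12\nu_{jk}\qquad\text{if }j=E\text{ or }k=E. \tag{12}$$
Use $F_{j0}=F_{jE}+F_{j\Delta}$ and $|z+z'|^2\le\frac32|z|^2+3|z'|^2$, and argue likewise for $F_{0j}$. For $j=1,2$ this gives
$$4n_{j0}\le3\nu_{jE}+12\nu_{j\Delta},\qquad4n_{0j}\le3\nu_{Ej}+12\nu_{\Delta j}. \tag{13}$$

**Step 4: the first term of (11).** Write $F_{00}=F_{EE}+G$, where $G=F_{E\Delta}+F_{\Delta E}+F_{\Delta\Delta}$. We claim that
$$\iint w\,e^{\mathrm im\theta_v}F_{EE}\,\overline G=0\qquad(m\in\mathbb Z).$$
For $m=0$ this is the orthogonality in $L^2(w)$. For $m\ne0$, the spectrum of $w\,e^{\mathrm im\theta_v}F_{EE}$ lies in
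$$\{|\xi_1-m\lambda_v^1\mathbf e|\le2\rho_v^1,\quad|\xi_2+m\lambda_v^2\mathbf e|\le2\rho_v^2\}.$$
This set is contained in $\Gamma_1\times(-\Gamma_2)$ or in $(-\Gamma_1)\times\Gamma_2$, where $\hat G=0$ by hypothesis. The claim follows.

Thus $F_{EE}$ and $G$ are orthogonal in $L^2(w')$. By (12) and $w'\le w$,
$$2n_{00}\le\nu_{EE}+2(\nu_{E\Delta}+\nu_{\Delta E}+\nu_{\Delta\Delta}). \tag{14}$$
Insert (13) and (14) into (11). Every $\nu_{jk}$ then has a coefficient no larger than in (10). This proves (9). $\square$

## 5. Proof of Theorem 2

### The $L^2$ bound

Let $T_i$ be classical, with symbol $m_i$. Put $C_\ell=C_T(\phi_\ell)$. Since $|\phi_\ell|\le1$, we have $\|C_\ell\|_{2\to2}\lesssim1$. By (1),
$$\widehat{C_\ell f}(\xi)=-\int\hat\phi_\ell(\xi-\zeta)\prod_{i=1}^2\big(m_i(\xi_i)-m_i(\zeta_i)\big)\hat f(\zeta)\,d\zeta. \tag{15}$$
By (F), the integrand vanishes unless
$$|\xi_i-\zeta_i-\lambda_\ell^i\mathbf e|\le\rho_\ell^i/10\qquad(i=1,2). \tag{16}$$
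By Young's inequality, changing the product in (15) by $O(1/K)$ changes the operator by $O(\varepsilon_\ell)$ in norm.

Decompose the identity as $L_\ell+Q_\ell+\Pi_\ell$. Here $L_\ell=E_\ell^1E_\ell^2$, the operator $Q_\ell$ is the Fourier projection onto $\{\xi_1\in S_\ell^1\}\cup\{\xi_2\in S_\ell^2\}$, and $\Pi_\ell$ projects onto the remaining frequencies. Disjointness of the shells gives
$$\sum_\ell\|Q_\ell f\|_2^2\le2\|f\|_2^2. \tag{17}$$

Every frequency of $\Pi_\ell$ has, for some $i$, an $i$-th component of size at least $K\lambda_\ell^i$. If $\xi$ or $\zeta$ is such a frequency, then (16) and homogeneity give $|m_i(\xi_i)-m_i(\zeta_i)|\lesssim1/K$. Hence
$$\|C_\ell\Pi_\ell\|_{2\to2}+\|\Pi_\ell C_\ell\|_{2\to2}\lesssim\varepsilon_\ell. \tag{18}$$

If $\zeta$ is a frequency of $L_\ell$, then (16) forces $\xi_i\in\Gamma_i\cap S_\ell^i$ for both $i$. In particular, $C_\ell L_\ell=Q_\ell C_\ell L_\ell$. Define $F$, independently of $\ell$, by
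$$\hat F(\zeta)=\hat f(\zeta)\prod_{i=1}^21_{\Gamma_i^c}(\zeta_i)\big(m_i(\mathbf e)-m_i(\zeta_i)\big).$$
Since $|m_i-m_i(\mathbf e)|\lesssim1/K$ on $\Gamma_i$, formula (15) gives
$$\|C_\ell L_\ell f+\phi_\ell L_\ell F\|_2\lesssim\varepsilon_\ell\|f\|_2.$$
The function $\hat F$ vanishes whenever $\zeta_1\in\Gamma_1$ or $\zeta_2\in\Gamma_2$, so Lemma 7 applies. Using $|\phi_\ell|^2\le w_\ell$ and (8), we get
$$\sum_\ell\|C_\ell L_\ell f\|_2^2\lesssim\|f\|_2^2. \tag{19}$$

The adjoint $C_\ell^*$ is the bi-commutator of $\bar\phi_\ell$ with the multipliers $\bar m_i$. Repeat the argument with $-\mathbf e$ and $-\Gamma_i$ in place of $\mathbf e$ and $\Gamma_i$. The hypothesis of Lemma 7 is invariant under this change, so (19) also holds for $C_\ell^*$.

Finally, (18) yields
$$|\langle C_\ell f,g\rangle|\lesssim\|C_\ell L_\ell f\|_2\|Q_\ell g\|_2+\|Q_\ell f\|_2\|C_\ell^*L_\ell g\|_2+\|Q_\ell f\|_2\|Q_\ell g\|_2+\varepsilon_\ell\|f\|_2\|g\|_2.$$
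Sum over $\ell$ using Cauchy–Schwarz, (8), (17) and (19). The result is
$$\|C_T(b_N)\|_{L^2\to L^2}\lesssim1. \tag{20}$$

### Other exponents

Let $q_i\le p_i$, and let $T$ be any pair of CZOs. For every $x$,
$$\big\|[b_N(x,\cdot),T_2]\big\|_{L^{p_2}\to L^{q_2}}\lesssim\chi_1(x)N^\kappa.$$
If $q_2<p_2$, this follows from Hölder's inequality and (5) with $s=r_2$. If $q_2=p_2$, it follows from (7) and the Coifman–Rochberg–Weiss bound $\|[u,T_2]\|_{L^{p_2}\to L^{p_2}}\lesssim\|u\|_{\rm BMO}$ [6]. Hölder's inequality in $x$ and the mixed-norm boundedness of $T_1$ now give
$$\|C_T(b_N)\|_{\vec p\to\vec q}\lesssim N^\kappa. \tag{21}$$

Let $T$ be classical and let $\delta$ be as in (b). Then $\delta<1/2$. Define
$$\frac1{p_i}=\delta+\frac{1-2\delta}{\tilde p_i},\qquad\frac1{q_i}=\delta+\frac{1-2\delta}{\tilde q_i}.$$
These exponents satisfy $1<\tilde q_i\le\tilde p_i<\infty$, and the corresponding $\tilde\kappa$ satisfies $(1-2\delta)\tilde\kappa=\kappa-\delta$. Interpolate between (20) and (21) at the new exponents, by the Riesz–Thorin theorem for mixed norms [3]. This proves (b).

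### The operators $U_i$

Choose a real $\psi_i\in C_c^\infty(B(\mathbf e,1/2))$ on $\mathbb R^{d_i}$ with $\psi_i=1$ on $B(\mathbf e,1/4)$. Let $U_i$ have the symbol
$$\sum_{N\ge1}\ \sum_{\ell\text{ a leaf of the $N$-th tree}}\psi_i(\xi_i/\lambda_\ell^i).$$
The terms are supported in distinct shells $S_\ell^i$. The symbol therefore satisfies the Mikhlin estimates of all orders, and $U_i$ is a self-adjoint convolution CZO.

By (F), $U_ib_N=b_N$. The polynomial $Z$ involves only internal vertices. So the $i$-th components of the frequencies of $f_N$ lie in the unit ball or in shells of internal vertices, and $U_if_N=0$. By (1), for every $b\in L^2$,
$$\langle C_U(b)f_N,b_N\rangle=-\langle bf_N,b_N\rangle. \tag{22}$$
For $b=b_N$ the modulus is $\iint\chi^3Z|B|^2\gtrsim N$, by (6). By (5),
$$\|f_N\|_{L^{p_1}L^{p_2}}\|b_N\|_{L^{q_1'}L^{q_2'}}\lesssim N^{1-1/p_2}N^{1/2-1/q_2'}=N^{1-\kappa}.$$
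Thus $\|C_U(b_N)\|_{\vec p\to\vec q}\gtrsim N^\kappa$. Together with (21) and the upper bounds of [1], this proves (a). $\square$

## 6. Proofs of the corollaries

**Proof of Corollary 3.** If $p_1<q_1$ or $p_2<q_2$, use [1] and Theorem 1.

Otherwise, suppose that $\mathcal N$ exists. Let $R_i$ be the first Riesz transform on $\mathbb R^{d_i}$, which is the Hilbert transform if $d_i=1$. For a large constant $c$, both $cR_i$ and $U_i+cR_i$ are symmetrically non-degenerate: take $z'=z+2t\mathbf e$ in the definition. Since $U_i=(U_i+cR_i)-cR_i$ and $C_T(b)$ is bilinear in $(T_1,T_2)$,
$$\|C_U(b_N)\|_{\vec p\to\vec q}\lesssim\mathcal N(b_N)\lesssim\|C_{(R_1,R_2)}(b_N)\|_{\vec p\to\vec q}.$$
This contradicts Theorem 2. $\square$

**Proof of Corollary 4.** By (5), $\|\chi ZB\|_{p'}\lesssim N^{3/2-1/p'}$. By (6), $N\lesssim\|\chi b_N\|_p\|\chi ZB\|_{p'}$. Combined with (5), this gives
$$\|b_N\|_p\sim\|\chi b_N\|_p\sim N^{1/2-1/p}\quad(1<p<\infty),\qquad\|b_N\|_1\lesssim N^{-1/2}. \tag{23}$$

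(i) Set
$$b=\sum_{k\ge1}k\,2^{-k/2}\,b_{2^k}.$$
The series converges in $L^2$, and $\langle C_T(b)f,g\rangle$ is continuous in $(b,f,g)\in L^2\times L^4\times L^4$. For classical $T$ and $1<p<\infty$, Theorem 2(b) therefore gives $\|C_T(b)\|_{L^p\to L^p}\lesssim\sum_kk2^{-\delta k}<\infty$.

Let $N=2^k$. Every monomial of $ZB$ contains a leaf variable, so it is non-constant. Hence both $b_N$ and $f_Nb_N$ have spectrum in the shells of the $N$-th tree, and are orthogonal to $b_{N'}$ for $N'\ne N$. By (22), (5) and (6),
$$|\langle C_U(b)f_N,b_N\rangle|=kN^{-1/2}\iint\chi^3Z|B|^2\gtrsim kN^{1/2}\gtrsim k\|f_N\|_2\|b_N\|_2.$$
So $C_U(b)$ is unbounded on $L^2$, and $b\notin\mathrm{BMO}_{\rm prod}$.

(ii) Take $d_1=d_2=1$. By the Cayley transform we may work on the product of two upper half-planes. There $H^p$ consists of the $L^p$ functions with spectrum in $[0,\infty)^2$, and $b_N\in H^1\cap H^2$.

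Let $P$ be the classical pair of projections onto positive frequencies. For $f,g\in H^2$, (1) gives
$$\langle C_P(b_N)\bar f,g\rangle=-\langle b_N,fg\rangle.$$
By (20), the Hankel forms $(f,g)\mapsto\langle fg,b_N\rangle$ are uniformly bounded. Each is Hilbert–Schmidt, since $b_N$ is a Schwartz function. The form with the symbol $b$ from (i) is a norm-convergent series of these, so it is compact.

Suppose that this form also had a symbol $\varphi\in L^\infty$. Test it on the $H^2\cap L^\infty$ functions
$$f=(x+\mathrm i)(y+\mathrm i)\,b_N,\qquad g=(x+\mathrm i)^{-1}(y+\mathrm i)^{-1},\qquad N=2^k.$$
This gives $kN^{-1/2}\|b_N\|_2^2\le\|\varphi\|_\infty\|b_N\|_1$. By (23), $k\lesssim\|\varphi\|_\infty$ for all $k$, which is impossible.

Suppose next that every $h\in H^1$ were a sum $\sum f_jg_j$ with $f_j,g_j\in H^2$ and $\sum\|f_j\|_2\|g_j\|_2<\infty$. The open mapping theorem would give $|\langle h,b_N\rangle|\lesssim\|h\|_1$ uniformly in $N$. Taking $h=b_N$ contradicts (23).

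(iii) The operator $C_H(b)$ is a fixed non-zero multiple of $C_P(b)$. For $f=e^{-2\mathrm i(x+y)}\chi$, formula (1) gives $C_P(b_N)f=-b_Nf$. By (23) and Theorem 2(b), for $p\ge2$ and every $\epsilon>0$,
$$N^{1/2-1/p}\lesssim\|C_H(b_N)\|_{L^p\to L^p}\lesssim_\epsilon N^{1/2-1/p+\epsilon}.$$
These growth rates are different for different $p$. $\square$
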